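\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbK}{\mathbb{K}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\renewcommand{\L}{\mathcal{L}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\ca}{\mathrm{C}^*}
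\newcommand{\id}{\operatorname{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Seq}{\operatorname{Seq}}
\newcommand{\spec}{\operatorname{sp}}
\newcommand{\ts}{\widetilde{\sigma}}
\newcommand{\ep}{\varepsilon}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\nor}[1]{\left\Vert #1\right\Vert}
\newcommand{\sme}{\stackrel{\textup{SME}}{\thicksim}}
\newcommand{\se}{\stackrel{\textup{SE}}{\thicksim}}

\begin{document}

\title{Shift Equivalence and Gauge Actions for C*-correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the effect of shift equivalence on Cuntz-Pimsner algebras and their gauge actions. We prove that shift equivalent non-degenerate, regular $\ca$-correspondences over separable $\ca$-algebras have Cuntz-Pimsner algebras that are gauge-equivariantly Morita equivalent after tensoring with $\O_\infty$. The factor $\O_\infty$ can be removed if both correspondences are proper multiples, or if both come from graphs.

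For graphs we obtain a complete classification: the gauge action on the $\ca$-algebra of any countable graph is determined up to conjugacy by scaled, ordered, equivariant $K$-theory. In particular, two finite essential matrices are shift equivalent if and only if their Pimsner dilations are strong Morita equivalent, if and only if their Cuntz-Krieger algebras are gauge-equivariantly stably isomorphic. This proves the $\ca$-algebraic form of Hazrat's conjecture.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%

A square matrix with non-negative integer entries defines a subshift of finite type, a $\ca$-correspondence and a Cuntz-Krieger algebra. Williams \cite{Wil73} described conjugacy of the subshifts by strong shift equivalence of the matrices, and he introduced shift equivalence as a weaker and more computable relation. Both make sense for $\ca$-correspondences. In particular, ${}_AE_A$ and ${}_BF_B$ are \emph{shift equivalent} (symb. $E\se F$) if there are correspondences ${}_AR_B$, ${}_BS_A$ and an $m\geq1$ with
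\begin{equation}\label{eq:se}
E^{\otimes m}\approx R\otimes S,\quad F^{\otimes m}\approx S\otimes R,\quad
E\otimes R\approx R\otimes F,\quad F\otimes S\approx S\otimes E,
\end{equation}
where $\approx$ denotes unitary equivalence. They are \emph{strong Morita equivalent} (symb. $E\sme F$) if $E\otimes M\approx M\otimes F$ for an imprimitivity bimodule $M$.

Muhly, Pask and Tomforde \cite{MPT08} showed that strong shift equivalence leads to Morita equivalent Cuntz-Pimsner algebras (see also \cite{BDR24b}). The main theorem of Kakariadis and Katsoulis \cite{KK14} asserts more: for full, non-degenerate, regular correspondences, $E\se F$ implies $E_\infty\sme F_\infty$ for the Pimsner dilations, and hence that $\O_E$ and $\O_F$ are Morita equivalent. However, Carlsen, Dor-On and Eilers \cite{CDE24} refuted the proof of \cite[Theorem 5.8]{KK14}, on which this assertion rests. The four unitaries in \eqref{eq:se} need not be compatible with one another. Two questions have remained.

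\begin{quote}
\noindent\textbf{Question 1.} Does $E\se F$ imply that $\O_E$ and $\O_F$ are Morita equivalent? Can the equivalence respect the gauge actions?

\noindent\textbf{Question 2.} Do shift equivalent finite essential matrices have strong Morita equivalent Pimsner dilations? Equivalently, are their Cuntz-Krieger algebras gauge-equivariantly stably isomorphic?
\end{quote}

Question 1 is recorded as open in \cite{LE26}. The answer is known to be positive when the four unitaries are \emph{aligned} \cite{Ery22,BDR24a,LE26}. A positive answer to Question 2 is the $\ca$-algebraic form of Hazrat's conjecture \cite{Haz13,BDR24a}. Bratteli and Kishimoto \cite{BK00} proved it for primitive matrices. (We recall an announcement by Eilers and Szab\'o for irreducible matrices, but know of no written account.) Related classification results concern amplified graphs \cite{ERS22} and graphs with disjoint cycles \cite{Vas25}. For general essential matrices two weaker conclusions are available. Ara, Hazrat and Li \cite{AHL22} obtain a stable isomorphism with no control on the gauge actions, and Bilich, Dor-On and Ruiz \cite{BDR24a} obtain an equivariant stable homotopy equivalence. The analogue of Question 2 for Leavitt path algebras was recently answered in the negative by Bilich and Dor-On \cite{BD26}.

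This paper has three objectives. The first is to answer both parts of Question 1 up to a tensor factor $\O_\infty$, on which the circle acts trivially (Theorem \ref{T:Oinfty}). The coefficient algebras are assumed separable, but we need no fullness, nuclearity, simplicity or alignment. The second is to remove that factor when each of $E$ and $F$ is a direct sum of two or more copies of some correspondence (Theorem \ref{T:multiples}). For instance, under the hypotheses of \cite{KK14} and separability, $E\se F$ always implies $(E\oplus E)_\infty\sme(F\oplus F)_\infty$.

The third objective is to answer Question 2 in the affirmative (Corollary \ref{C:Hazrat}). Thus for Cuntz-Krieger algebras the implication asserted in \cite{KK14} is true, and is an equivalence. We prove considerably more: equivariant $K$-theory classifies the gauge actions of \emph{all} countable graphs, with sinks, sources and infinite emitters allowed, both up to conjugacy and up to Morita equivalence (Theorem \ref{T:class}). We do not settle Question 1 for arbitrary correspondences without the factor $\O_\infty$.

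Our method accepts that the unitaries in \eqref{eq:se} are incompatible. They still give equivariant homomorphisms in both directions, whose compositions are Cuntz-type endomorphisms $\lambda_u$. By Elliott's intertwining it is enough to invert $\lambda_u$ up to approximate unitary equivalence, and this is a question about approximate coboundaries for a shift. In the simple case such questions are treated with Rokhlin towers \cite{HO84,Ror95,EK97,BK00}. The shifts that we meet need not have any. We replace them by a spectral argument for commutators (Lemma \ref{L:gap} and Proposition \ref{P:comm}) and, at sinks and cycles, by a differentiation along an analytic path (Lemma \ref{L:terminal}).

Section \ref{S:prel} fixes notation and Section \ref{S:endo} makes the reduction to $\lambda_u$. Sections \ref{S:Oinfty}, \ref{S:towers} and \ref{S:graphs} treat the three objectives in turn. In Section \ref{S:app} we return to Pimsner dilations.

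%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{S:prel}
%%%%%%%%%%%%%%%%

We use the terminology of \cite{KK14} for correspondences. Throughout, $A$ and $B$ are separable, and ${}_AE_A$, ${}_BF_B$ are non-degenerate and \emph{regular}, i.e., the left actions are injective and by compact operators. We regard $A$ as a subalgebra of $\O_E$ and write $t^n\colon E^{\otimes n}\to\O_E$ for the canonical maps, with $t=t^1$. Our hypotheses imply that $A$ contains an approximate unit for $\O_E$, and that multiplication $E^{\otimes n}\otimes_A\O_E\to\O_E$ is a unitary. We put $\Seq(C)=\ell^\infty(C)/c_0(C)$ for a $\ca$-algebra $C$.

\subsection{Circle actions}
A \emph{$\bbT$-algebra} is a separable $\ca$-algebra $\P$ with a continuous circle action $\gamma$. We write $\P_n=\{y\mid\gamma_z(y)=z^ny\}$ for the elements of \emph{degree} $n$. Cuntz-Pimsner algebras carry their gauge actions, except that the tensor factor $\O_\infty$ always carries the trivial action. Let $\H_\bbT=\ell^2(\bbZ\times\bbN)$, where the basis vector indexed by $(n,i)$ has degree $n$, and let $\bbK_\bbT=\K(\H_\bbT)$. Then $\P$ is equivariantly Morita equivalent to $\P\otimes\bbK_\bbT$.

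A \emph{morphism} is an equivariant $*$-homomorphism. We write $\varphi\sim_a\psi$ if $\Ad x_n\circ\varphi\to\psi$ pointwise for some invariant unitaries $x_n$. In Sections \ref{S:endo}--\ref{S:towers} morphisms are non-degenerate and the $x_n$ are multipliers. In Section \ref{S:graphs} morphisms are arbitrary and the $x_n$ lie in the unitization. In either setting $\sim_a$ is an equivalence relation compatible with composition. A morphism is \emph{approximately invertible} if it has a two-sided inverse modulo $\sim_a$.

\begin{lemma}\label{L:Elliott}
Let $\varphi\colon\P\to\Q$ and $\psi\colon\Q\to\P$ be morphisms. If $\psi\varphi$ and $\varphi\psi$ are approximately invertible, then $\varphi\sim_a\varphi'$ for an equivariant isomorphism $\varphi'$. In particular $\varphi$ is approximately invertible.
\end{lemma}
\begin{proof}
Modulo $\sim_a$, the map $\varphi$ has a left and a right inverse. After changing $\psi$ we may thus assume that $\psi\varphi\sim_a\id$ and $\varphi\psi\sim_a\id$. Elliott's intertwining \cite[Corollary 2.3.4]{Ror02} now applies with invariant unitaries. Namely, choose inductively $\varphi_n=\Ad x_n\circ\varphi$ and $\psi_n=\Ad y_n\circ\psi$ so that $\psi_n\varphi_n$ and $\varphi_{n+1}\psi_n$ are within $2^{-n}$ of the identity on increasing finite sets, which have dense unions and contain the images of the earlier sets. Then $(\varphi_n)$ and $(\psi_n)$ converge to mutually inverse morphisms.
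\end{proof}

\subsection{Approximate coboundaries}
Let $\sigma$ be a $*$-endomorphism, not necessarily unital, of a unital $\ca$-algebra $D$. Then $\ts(x)=1+\sigma(x-1)$ defines an endomorphism of the unitary group $U(D)$.

\begin{definition}
For $u\in U(D)$ put
\[
\delta(u)=\inf_{x\in U(D)}\nor{u\ts(x)-x},\qquad u_{[n]}=u\,\ts(u)\cdots\ts^{n-1}(u),\qquad u_{[0]}=1.
\]
We call $u$ an \emph{approximate coboundary} if $\delta(u)=0$.
\end{definition}

The function $\delta$ is $1$-Lipschitz. Since $u_{[n]}^*u\,\ts(u_{[n]})=\ts^n(u)$, we have
\begin{equation}\label{eq:delta}
\delta(xu\,\ts(x)^*)=\delta(u)=\delta(\ts^n(u))\qquad(x\in U(D),\ n\geq0).
\end{equation}
When $\sigma$ is unital, $\fD$ denotes the direct limit of $D\stackrel{\sigma}{\to}D\stackrel{\sigma}{\to}\cdots$. It comes with a unital $*$-homomorphism $\iota\colon D\to\fD$ and an automorphism $\alpha$ such that $\alpha\iota=\iota\sigma$ and $\bigcup_n\alpha^{-n}\iota(D)$ is dense.

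\subsection{Graphs}
For a countable graph $G=(G^0,G^1,r,s)$, the algebra $\ca(G)$ is universal for orthogonal projections $p_v$ and partial isometries $s_e$ with orthogonal ranges such that $s_e^*s_e=p_{r(e)}$, $s_es_e^*\leq p_{s(e)}$, and $p_v=\sum_{s(e)=v}s_es_e^*$ whenever this sum is finite and non-empty. See \cite{Rae05}, where the arrows are reversed, and \cite{DT05}. For finite $G$ let $D(G)$ be the AF algebra $\bigoplus_vp_v\ca(G)_0p_v$, with the endomorphism $\sigma(d)=\sum_es_eds_e^*$. Note that $s_ed=\sigma(d)s_e$ for $d\in D(G)$.

%%%%%%%%%%%%%%%%
\section{Endomorphisms Associated with a Shift Equivalence}\label{S:endo}
%%%%%%%%%%%%%%%%

Let $D_n=D_n(E)$ be the commutant of the left action of $A$ in $\L(E^{\otimes n})$. The formula $d\cdot t^n(\eta)y=t^n(d\eta)y$ makes $D_1\subseteq D_2\subseteq\cdots$ into algebras of invariant multipliers of $\O_E$ that commute with $A$. Let $D=D(E)$ be the closure of their union. The maps $d\mapsto\id_E\otimes d$ define a unital endomorphism $\sigma$ of $D$ with $t(\xi)d=\sigma(d)t(\xi)$, and $D_n$ commutes with $\sigma^n(D)$.

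For $u\in U(D)$, universality gives a non-degenerate morphism $\lambda_u$ of $\O_E$ that fixes $A$ and sends $t(\xi)$ to $ut(\xi)$. This construction goes back to Cuntz; see \cite{CHS12} for graphs. Since $\Ad x=\lambda_{x\sigma(x)^*}$ for $x\in U(D)$, we have $\lambda_u\sim_a\id$ whenever $\delta(u)=0$. Not every $\lambda_u$ is approximately inner, as the rotations of $C(\bbT)$ show. The next lemma lets us restrict attention to commutators.

\begin{lemma}\label{L:c}
If $u\in U(D_n)$, then $\lambda_u\lambda_{u^*}=\lambda_{c(u)}$, where $c(u)=u_{[n]}u^*u_{[n]}^*u$ is a commutator of two unitaries of $D_{2n}$.
\end{lemma}
\begin{proof}
We have $\lambda_u(t^n(\eta))=u_{[n]}t^n(\eta)$. Hence the extension of $\lambda_u$ to the multipliers satisfies $\lambda_u(d)=u_{[n]}du_{[n]}^*$ for $d\in D_n$. Now $\lambda_u\lambda_{u^*}(t(\xi))=\lambda_u(u^*)ut(\xi)$.
\end{proof}

The modules in the following proof come from \cite{MS19,Ery22,BDR24a}. Alignment means that the unitaries $u$ and $u'$ constructed there are trivial.

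\begin{proposition}\label{P:reduction}
If $E\se F$, then there are non-degenerate morphisms
\[
\varphi\colon\O_E\otimes\bbK_\bbT\to\O_F\otimes\bbK_\bbT,\qquad\psi\colon\O_F\otimes\bbK_\bbT\to\O_E\otimes\bbK_\bbT,
\]
and unitaries $u\in D_{m+1}(E)$, $u'\in D_{m+1}(F)$, such that $\psi\varphi$ and $\varphi\psi$ are conjugate by invariant unitary multipliers to $\lambda_u\otimes\id$ and $\lambda_{u'}\otimes\id$, respectively.
\end{proposition}
\begin{proof}
Replacing $R,S$ by $\overline{AR},\overline{BS}$ changes none of the tensor products in \eqref{eq:se}, so we assume that they are non-degenerate. Both are injective, because $E^{\otimes m}$ and $F^{\otimes m}$ are. Thus $T\mapsto T\otimes\id_S$ is isometric on $\L(R)$. Let $(k_i)$ be an approximate unit of $\K(R)$ and let $a\in A$. As $a\otimes\id_S$ is compact, $\nor{k_ia-a}=\nor{(k_ia-a)\otimes\id_S}\to0$. Hence $R$ is regular, and so is $S$ by symmetry.

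Fix unitaries $\Phi\colon E\otimes R\to R\otimes F$ and $\Psi\colon F\otimes S\to S\otimes E$, and let $M=R\otimes_B\O_F$. Applying $\Phi$ and then multiplying gives an $A$-linear unitary $W\colon E\otimes_AM\to M$. The left action of $A$ and the operators $W(\xi\otimes\,\cdot\,)$ form a representation of $E$. It is covariant, since $k\in\K(E)$ is represented by $W(k\otimes\id)W^*$. So $\O_E$ acts on $M$. It acts non-degenerately and by compact operators, because $A$ does. Define the $\O_F$-$\O_E$-correspondence $N=S\otimes_A\O_E$ in the same way. Both are equivariant if $z\in\bbT$ acts by $\id\otimes\gamma_z$ on $M$ and by $z^m\id\otimes\gamma_z$ on $N$.

As equivariant Hilbert modules,
\[
M\otimes_{\O_F}N\approx R\otimes S\otimes\O_E\approx E^{\otimes m}\otimes\O_E\approx\O_E.
\]
Let $u\in D_{m+1}(E)$ be the unitary $(\id_R\otimes\Psi)(\Phi\otimes\id_S)\colon E\otimes R\otimes S\to R\otimes S\otimes E$, transported by $R\otimes S\approx E^{\otimes m}$. Under the displayed identification $A$ acts by multiplication, while $t(\xi)$ sends $t^m(\eta)y$ to $t^{m+1}(u(\xi\otimes\eta))y=ut(\xi)t^m(\eta)y$. So the left action is $\lambda_u$. Likewise $N\otimes M$ is $\O_F$ with a left action $\lambda_{u'}$.

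In particular $M$ and $N$ are full. They are countably generated, since a separable algebra acts on each non-degenerately by compact operators. By Mingo and Phillips \cite{MP84}, a full, countably generated, equivariant Hilbert module $M$ over a $\bbT$-algebra $\Q$ satisfies $M\otimes\H_\bbT\approx\Q\otimes\H_\bbT$ equivariantly. Hence $M\otimes\bbK_\bbT\approx\O_F\otimes\bbK_\bbT$ and $N\otimes\bbK_\bbT\approx\O_E\otimes\bbK_\bbT$. The left actions become morphisms $\varphi$ and $\psi$, and their compositions are described by the tensor products computed above.
\end{proof}

%%%%%%%%%%%%%%%%
\section{Tensoring with $\O_\infty$}\label{S:Oinfty}
%%%%%%%%%%%%%%%%

In this section $(\fD,\alpha)$ is the direct limit of $(D(E),\sigma)$, and $J$ is the closed ideal of $\fD$ generated by the elements $[a,b]=ab-ba$. Elements of the dense $*$-subalgebra $\bigcup_{n,k}\alpha^{-n}\iota(D_k)$ are called \emph{local}. If $a,b$ are local, then $[a,\alpha^n(b)]=0$ for all but finitely many $n\in\bbZ$. We put $\fA=\fD\otimes\O_\infty$, and we keep writing $\alpha$ for the automorphisms induced on tensor products and sequence algebras.

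\begin{lemma}\label{L:gap}
Let $\rho$ be a unital representation of $\fD$ on a Hilbert space, and let $T$ be a unitary with $\Ad T\circ\rho=\rho\circ\alpha$. If $\spec(T)\neq\bbT$, then $\rho(J)=0$.
\end{lemma}
\begin{proof}
Suppose not. We suppress $\rho$ and restrict to the essential subspace of $J$, which reduces $\fD$ and $T$. Then $J$ annihilates no non-zero vector. Let $\Omega=\bbT\setminus\spec(T)$, a non-empty open set.

\smallskip
\noindent\emph{Claim.} If $\zeta^2=\omega_1\omega_2$ with $\omega_1,\omega_2\in\Omega$, then $\zeta\in\Omega$.

\noindent\emph{Proof of Claim.} For $\theta=\omega_1\bar\zeta$ we have $\zeta\theta=\omega_1$ and $\zeta\bar\theta=\omega_2$. Choose closed arcs $Z$ and $\Theta$ around $\zeta$ and $\theta$ with $Z\Theta\cup Z\Theta^{-1}\subseteq\Omega$. Choose a smooth $g$ that vanishes on this union and equals $1$ on $\spec(T)$, and a smooth real $h$ supported in $Z$ with $h(\zeta)=1$. For local $b$ and smooth $f$ supported in $\Theta$ put $b_f=\sum_n\widehat f(n)\alpha^n(b)\in\fD$. Multiplying absolutely convergent Fourier series gives
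\[
g(T)b_fh(T)=\sum_{k,l}\widehat K(k,l)T^kbT^l,\quad\text{where }K(\mu,\nu)=g(\mu)f(\mu\bar\nu)h(\nu)=0.
\]
Thus $b_fh(T)=0$. Interchanging $g$ and $h$ gives $h(T)b_f=0$.

Let $\xi$ be in the range of $h(T)$, so that $b_f\xi=b_f^*\xi=0$. For local $a$,
\[
\sum_n\widehat f(n)\langle[a,\alpha^n(b)]\xi,\xi\rangle=\langle[a,b_f]\xi,\xi\rangle=0.
\]
The left side is the integral of $f$ against a trigonometric polynomial. That polynomial vanishes on $\Theta$, so all its coefficients vanish. In particular $\langle[a,b]\xi,\xi\rangle=0$, so $\xi$ defines a trace on $\fD$. The left kernel of a trace is a two-sided ideal. Hence $[a,b_f]d\xi=0$ for all $d\in\fD$, and the same argument with polynomials gives $[a,b]d\xi=0$. Thus $J\xi=0$, and so $\xi=0$. Therefore $h(T)=0$, which proves the claim.

\smallskip
By the claim and induction on $k$, the set $\Omega$ is invariant under multiplication by the $2^k$-th roots of unity, for every $k$. Being open and non-empty it equals $\bbT$. So $\spec(T)$ is empty, a contradiction.
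\end{proof}

\begin{lemma}\label{L:dom}
Let $v,w$ be unitaries in $1+J\otimes\O_\infty\subseteq\fA$. Then there is an isometry $y\in\Seq(\fA\otimes\O_\infty)$ with $v\alpha(y)=yw$.
\end{lemma}
\begin{proof}
Let $U$ be the canonical unitary of $\fA\rtimes_\alpha\bbZ$ and put $V=vU$, $W=wU$. We first show that $\spec\pi(W)\subseteq\spec\pi(V)$ for every unital representation $\pi$ of the crossed product. Suppose that $\spec\pi(V)\neq\bbT$. The unitaries $\pi(U^nVU^{-n})=\pi(\alpha^n(v)U)$ define a unitary $T$ in the sequence algebra of the image of $\pi$, with $\spec(T)\neq\bbT$. Since $\alpha^n(v)$ asymptotically commutes with $\fD\otimes1$, the unitary $T$ implements $\alpha$ on the constant sequences from $\pi(\fD\otimes1)$. Lemma \ref{L:gap} gives $\pi(J\otimes1)=0$, so $\pi(V)=\pi(W)$. This proves the inclusion.

It follows that for $f\in C(\bbT)$ the element $f(W)$ lies in the closed ideal generated by $f(V)$. Let $\ep>0$, and take a finite partition of unity $(f_j)$ on $\bbT$ with each $f_j$ supported within $\ep/4$ of a point $\zeta_j$. Approximate $f_j(W)$ by a finite sum $\sum_kb_{jk}^*f_j(V)b_{jk}$, and list the elements $f_j(V)^{1/2}b_{jk}$ as $(c_i)$. If the approximations are close enough, then comparison with $\sum_j\zeta_jf_j(W)$ gives
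\[
\Big\Vert\sum_ic_i^*c_i-1\Big\Vert<\ep,\qquad\Big\Vert\sum_ic_i^*Vc_i-W\Big\Vert<\ep.
\]
We may assume that each $c_i$ is a finite sum $\sum_nV^ny_{in}$ with $y_{in}\in\fA$. Choose isometries $s_{in}\in\O_\infty$ with orthogonal ranges and put $y=\sum_{i,n}y_{in}\otimes s_{in}$. Taking the components of degree $0$ and $1$, respectively, for the dual action in these two inequalities, we obtain $\nor{y^*y-1}<\ep$ and $\nor{y^*Vy-W}<\ep$. Hence
\[
\nor{v\alpha(y)-yw}^2=\nor{(Vy-yW)^*(Vy-yW)}<4\ep.
\]
Now let $\ep$ run through a sequence tending to $0$.
\end{proof}

The cancellation along a path in the next proof is modelled on the homotopy arguments in the classification of purely infinite algebras \cite{Phi00}. We use Cuntz's theorem that two full, properly infinite projections with the same $K_0$-class are equivalent \cite{Cun81}, \cite[Proposition 4.1.4]{Ror02}. We also use that $\O_\infty$ is isomorphic to its finite and infinite tensor powers \cite[Theorem 7.2.6]{Ror02}.

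\begin{proposition}\label{P:comm}
If $a,b$ are unitaries in $1+J$ and $v=aba^*b^*$, then $v\otimes1$ is an approximate coboundary in $(\fA,\alpha)$.
\end{proposition}
\begin{proof}
For a projection $g\neq0,1$ of $\O_\infty$ put $a_g=1+(a-1)\otimes g$, and similarly for $b$ and $v$. Then $v\otimes1=v_gv_{1-g}$ and $v_g=a_gb_ga_g^*b_g^*$. The projection $g$ is equivalent, hence homotopic, to a projection $g'$ orthogonal to it, and $a_g$ commutes with $b_{g'}$. Moving $b_g$ to $b_{g'}$ joins $v_g$ to $1$ through unitaries of $1+J\otimes\O_\infty$. The same holds for $v_{1-g}$. So, given $\ep>0$, there are unitaries $v_0=1,v_1,\dots,v_n=v\otimes1$ in $1+J\otimes\O_\infty$ with $\nor{v_j-v_{j-1}}<\ep$.

Let $\fB=\Seq(\fA\otimes\O_\infty)$, and let $\fC\subseteq M_{n+1}(\fB)$ be the fixed point algebra of $\Ad(\operatorname{diag}(v_0,\dots,v_n))\circ\alpha$. By Lemma \ref{L:dom}, each diagonal matrix unit $e_{jj}$ is subequivalent in $\fC$ to every other one. Thus each is full in $\fC$.

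Suppose that $h_0,\dots,h_n\in\O_\infty$ are non-zero projections with sum $1$, and that $[h_j]=0$ in $K_0(\O_\infty)=\bbZ$ for all $j$ except $j=i$. Then $e_{ii}\otimes1$ and $\sum_je_{jj}\otimes h_j$ are full, properly infinite projections of $\fC\otimes\O_\infty$ with the same $K_0$-class. A partial isometry from the first to the second is a column $(y_j)$ over $\fB\otimes\O_\infty$ with
\[
\sum_jy_j^*y_j=1,\qquad y_jy_k^*=\delta_{jk}(1\otimes h_j),\qquad v_j\alpha(y_j)=y_jv_i.
\]
Therefore $x=\sum_jy_j$ is a unitary, and $\sum_jv_j\otimes h_j=xv_i\alpha(x)^*$.

Now choose non-zero projections $g_0,\dots,g_n$ of class $1$ and $f_1,\dots,f_n$ of class $-1$ in $\O_\infty$, with total sum $1$. Put $f_0=f_{n+1}=0$. Apply the previous paragraph first with $h_j=g_j+f_j$ and $i=0$, and then with $h_j=g_j+f_{j+1}$ and $i=n$. The two unitaries $\sum_jv_j\otimes h_j$ differ by $\sum_j(v_j-v_{j-1})\otimes f_j$, which has norm less than $\ep$. By \eqref{eq:delta} we get $\delta(v_n)<\ep$ in $\fB\otimes\O_\infty$. This algebra maps equivariantly into $\Seq(\fA\otimes\O_\infty\otimes\O_\infty)$, whose unitaries lift to sequences of unitaries. Hence $\delta(v\otimes1)<\ep$ in $\fD\otimes\O_\infty^{\otimes3}\simeq\fA$.
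\end{proof}

We arrive at the first main result.

\begin{theorem}\label{T:Oinfty}
Let $E$ and $F$ be non-degenerate, regular $\ca$-correspondences over separable $\ca$-algebras. If $E\se F$, then $(\O_E\otimes\O_\infty,\gamma\otimes\id)$ and $(\O_F\otimes\O_\infty,\gamma\otimes\id)$ are equivariantly Morita equivalent.
\end{theorem}
\begin{proof}
Write $\Lambda_u=\lambda_u\otimes\id_{\O_\infty}$. By Proposition \ref{P:reduction}, Lemma \ref{L:Elliott} and symmetry, it suffices to show that $\Lambda_u$ is approximately invertible for every $u\in U(D_n(E))$.

Let $v$ be $c(u)$ or $c(u^*)$. Then $\iota(v)\in1+J$, and hence $\iota(v_{[k]})\in1+J$ for all $k$. So Proposition \ref{P:comm} applies to $\iota(w)$, where $w$ is either of $c(v)$ and $c(v^*)$. The algebra $\fA$ is the direct limit of copies of $D\otimes\O_\infty$, and its unitaries are approximated by unitaries from the finite stages. Thus for each $\ep>0$ there is an $N$ with $\delta(\sigma^N(w)\otimes1)<\ep$ in $D\otimes\O_\infty$. By \eqref{eq:delta}, $\delta(w\otimes1)=0$ there.

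Identify $\O_\infty$ with its infinite tensor power. Choose unitaries $x_k$ in the tensor product of $D$ with the $k$-th factor so that $x_k(\sigma\otimes\id)(x_k)^*\to w\otimes1$. Then $\Ad x_k\to\Lambda_w$ pointwise. By Lemma \ref{L:c}, $\Lambda_v$ is therefore approximately invertible, with inverse $\Lambda_{v^*}$. In other words, both $\Lambda_u\Lambda_{u^*}$ and $\Lambda_{u^*}\Lambda_u$ are approximately invertible. Lemma \ref{L:Elliott} completes the proof.
\end{proof}

Since $\O_\infty$ is simple, nuclear and $KK$-equivalent to $\bbC$, we obtain the following.

\begin{corollary}
If $E\se F$, then $\O_E$ and $\O_F$ are $KK^\bbT$-equivalent and have equivariantly homeomorphic primitive ideal spaces. If both absorb $\O_\infty$ tensorially, then they are strong Morita equivalent.
\end{corollary}

%%%%%%%%%%%%%%%%
\section{Rokhlin Towers and Multiples}\label{S:towers}
%%%%%%%%%%%%%%%%

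The first two lemmas of this section are variants of known results. Lemma \ref{L:Rokhlin} follows the method of Kishimoto \cite{Kis96} (see also \cite{EK97,BK00}), and Lemma \ref{L:tower} follows Herman and Ocneanu \cite{HO84}. We include proofs, since we need periodic graphs in the first and a non-unital setting in the second. Throughout this section $H$ is a finite strongly connected graph that has an edge and is not a single cycle.

\begin{lemma}\label{L:Rokhlin}
For every $n\geq1$ there are integers $h_1,h_2\geq n$, projections $e_{ij}\in D(H)$ \textup{(}$i=1,2$, $j\in\bbZ/h_i\bbZ$\textup{)} with sum $1$, and a unitary $a\in D(H)$, such that $\nor{a-1}<7/n$ and $a\sigma(e_{ij})a^*=e_{i,j+1}$.
\end{lemma}
\begin{proof}
Let $H$ have period $p$, and let $q$ be the sum of the vertex projections in one cyclic class. Then $q,\sigma(q),\dots,\sigma^{p-1}(q)$ are central projections with sum $1$. The system $(qD(H),\sigma^p)$ is that of the primitive graph formed by the paths of length $p$ starting in this class. Given $e_{ij}$ and $a$ for this system, the projections $\sigma^k(e_{ij})$, $0\leq k<p$, and the unitary $a+1-q$ work for $H$. So we assume that the adjacency matrix $A_H$ is primitive.

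For large $k$, the elements $s_\mu s_\nu^*\in D(H)$ with $|\mu|=|\nu|=k$ span an algebra $D_k\simeq\bigoplus_{v,w}M_{A_H^k(v,w)}$. The inclusion $D_k\subseteq D_{k+1}$ sends a matrix of ranks $X$ to $XA_H$, while $\sigma$ sends it to $A_HX$. Hence $\fD$ has a stationary Bratteli diagram given by the primitive map $X\mapsto A_HXA_H$. So $\fD$ is a simple AF algebra with a unique trace $\tau$, and $\tau(e)<\tau(f)$ implies $e\precsim f$ for projections. Taking $X$ to be the identity matrix and $k$ large gives non-zero projections of arbitrarily small trace whose $K_0$-classes are fixed by $\alpha$.

The diagonal of $\fD$ is the algebra of continuous functions on the two-sided path space, where $\tau$ defines a non-atomic, hence aperiodic, invariant measure. Fix $M$. By the classical Rokhlin lemma and approximation by clopen sets, there is a projection $e$ such that $e,\alpha(e),\dots,\alpha^M(e)$ are orthogonal and $\tau(e)$ is as close to $1/(M+1)$ as we wish. Shrinking $e$ slightly, we may assume that its class is fixed by $\alpha$. A partial isometry from $e$ to $\alpha(e)$ and its translates then generate matrix units $(f_{ij})_{i,j=0}^M$ with $f_{00}=e$ and $\alpha(f_{ij})=f_{i+1,j+1}$ for $i,j<M$.

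\smallskip
\noindent\emph{Step 1.} Fix $N,l\geq1$. Take a multiple $K>l$ of $N$ so large that, for $M=K+l$, we can arrange $K\tau(e)>N/(N+1)$. Let the matrix units act on $\bbC^{M+1}$, with basis $(\eta_j)$ and forward shift $S$. Put
\[
\xi_j=\sin\Big(\frac{\pi j}{2l}\Big)\eta_j+\cos\Big(\frac{\pi j}{2l}\Big)\eta_{j+K}\quad(0\leq j<l),\qquad\xi_j=\eta_j\quad(l\leq j\leq K).
\]
Then $\xi_0,\dots,\xi_{K-1}$ are orthonormal and $\xi_K=\xi_0$. The vectors $S\xi_j-\xi_{j+1}$, $j<K$, are orthogonal and have norm at most $\pi/2l$. So the projections $f_i$ onto the span of $\{\xi_j\mid j\equiv i\bmod N\}$ satisfy $\nor{\alpha(f_i)-f_{i+1}}\leq\pi/l$ for $i\in\bbZ/N\bbZ$. Also $\tau(1-\sum_if_i)<1/(N+1)<\tau(f_0)$. Letting $l\to\infty$, we obtain in $\Seq(\fD)$ orthogonal projections $f_0,\dots,f_{N-1}$ that are permuted cyclically by $\alpha$, and a $w$ with $w^*w=1-\sum_if_i$ and $ww^*\leq f_0$.

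\smallskip
\noindent\emph{Step 2.} Take $N=nL$, and put $g_j=\sum_{i<L}f_{j+ni}$ and $y=L^{-1/2}\sum_{i<L}\alpha^{ni}(w)$. Then $\alpha$ permutes $g_0,\dots,g_{n-1}$ cyclically, $y^*y=1-\sum_jg_j$, $yy^*\leq g_0$, and $\nor{\alpha^n(y)-y}\leq2L^{-1/2}$. By a diagonal argument as $L\to\infty$, these relations can be realized in $\Seq(\fD)$ with $\alpha^n(y)=y$.

The projections $e_{1j}=g_j-\alpha^j(yy^*)$ form a cyclic tower of height $n$. If $y=0$, take $e_{2j}=0$ and $a=1$. Otherwise $y,\dots,\alpha^{n-1}(y)$ generate a copy of $M_{n+1}$ with unit $1-\sum_je_{1j}$. On it $\alpha=\Ad b$ for a unitary $b$ with eigenvalues $e^{2\pi ik/n}$, $0\leq k\leq n$. Replacing these by $e^{2\pi ik/(n+1)}$ gives a unitary $b'$ with $\nor{b'-b}\leq2\pi/(n+1)$. It permutes cyclically some orthogonal minimal projections $e_{20},\dots,e_{2n}$ of $M_{n+1}$. Put $a=b'b^*+\sum_je_{1j}$.

This gives the required relations in $\Seq(\fD)$, with $\nor{a-1}\leq2\pi/(n+1)$. Lift the partition of unity and the unitary to some $\alpha^{-k}\iota(D(H))$, where the relations hold up to an arbitrarily small error. Remove the error by multiplying $a$ by a unitary close to $1$, and apply $\alpha^k$. As $\iota$ is injective here, the proof is complete.
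\end{proof}

\begin{lemma}\label{L:tower}
Let $\sigma$ be an endomorphism of a unital $\ca$-algebra $D$, and let $I_1\subseteq I_2\subseteq\cdots$ be $\ca$-subalgebras with units $q_k$ and with $\sigma(I_k)\subseteq I_{k+1}$. Suppose that there are $*$-homomorphisms $\kappa_k\colon D(H)\to D\cap I_k'$ such that
\[
\kappa_k(1)=q_k,\qquad q_k\sigma(\kappa_k(d))=\kappa_k(\sigma(d))\quad(d\in D(H)).
\]
Let $u\in U(D)$ and $C>0$. If each $u_{[h]}$ is joined to $1$ by a path of unitaries of length at most $C$ in some $1+I_k$, then $\delta(u)=0$.
\end{lemma}
\begin{proof}
Fix $n$, take $h_i,e_{ij},a$ from Lemma \ref{L:Rokhlin}, and put $L=\max(h_1,h_2)$ and $u'=\ts^L(u)$. Choose unitaries $w_{i0}=1,w_{i1},\dots,w_{ih_i}=u_{[h_i]}^*$ in some $1+I_k$, with consecutive distances at most $C/n$. The unitaries
\[
y_{ij}=\ts^L(u_{[j]})\,\ts^{L-h_i+j}(w_{ij})\qquad(0\leq j\leq h_i)
\]
satisfy $y_{i0}=y_{ih_i}=1$ and $\nor{u'\ts(y_{ij})-y_{i,j+1}}\leq C/n$. Choose $K$ so that $u'$, the $y_{ij}$ and the $\ts(y_{ij})$ lie in $1+I_K$. Summing over $i=1,2$ and $0\leq j<h_i$, define the unitary $x=1+\sum(y_{ij}-1)\kappa_K(e_{ij})$. The hypotheses on $\kappa_K$ give
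\[
u'\ts(x)=1+\sum\big(u'\ts(y_{ij})-1\big)\kappa_K(\sigma(e_{ij})).
\]
Conjugation by $1+\kappa_K(a-1)$ replaces $\sigma(e_{ij})$ by $e_{i,j+1}$ in this formula, and the result is within $C/n$ of $x$. Hence $\delta(u)=\delta(u')\leq(C+14)/n$.
\end{proof}

We call $E$ a \emph{proper multiple} if $E\approx E_0\otimes\bbC^d$ for a correspondence $E_0$ over $A$ and an integer $d\geq2$.

\begin{theorem}\label{T:multiples}
Let $E$ and $F$ be non-degenerate, regular $\ca$-correspondences over separable $\ca$-algebras, each of which is a proper multiple. If $E\se F$, then $\O_E$ and $\O_F$ are gauge-equivariantly Morita equivalent.
\end{theorem}
\begin{proof}
By Proposition \ref{P:reduction} and Lemmas \ref{L:Elliott} and \ref{L:c}, it suffices to show that $\delta(v)=0$ when $v$ is a commutator of two unitaries of $D_k(E)$. We have $D_l(E)=D_l(E_0)\otimes M_d^{\otimes l}$. So $D(E)$ contains, unitally and equivariantly, the algebra $D(H)=M_{d^\infty}$ of the graph with one vertex and $d$ loops. We apply Lemma \ref{L:tower} with $I_l=D_l(E)$ and $\kappa_l=\sigma^l$. It remains to find the paths.

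Group the factors of $v_{[h]}$ into consecutive blocks $b_1,\dots,b_N$ of $k$ factors each, the last one possibly shorter. Non-adjacent blocks commute. If group elements are indexed by the vertices of a finite tree and non-adjacent ones commute, then their products in any two orders are conjugate \cite[Ch.~V, \S6, Lemma 1]{Bou68}. Thus $v_{[h]}$ is conjugate to $(b_1b_3\cdots)(b_2b_4\cdots)$. Within either bracket the blocks are built from unitaries in mutually commuting algebras. So the product of the $i$-th factors of its blocks is a single commutator. Hence $v_{[h]}$ is a product of $2k$ commutators in $U(D_l)$, where $l=h+k$.

There is a unital copy of $M_d$ in $D_{l+1}$ that commutes with $D_l$. As in the proof of Proposition \ref{P:comm}, write a commutator $aba^*b^*$ in $U(D_l)$ as the product of the $a_gb_ga_g^*b_g^*$ over the $d$ minimal diagonal projections $g$. Rotating $g$ inside $b_g$ to another diagonal projection joins each factor to $1$ by a path of length at most $2\pi$. So we may take $C=4\pi kd$.
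\end{proof}

\begin{remark}\label{R:double}
If $E\se F$ via $R,S$ with lag $m$, then $E\otimes\bbC^d\se F\otimes\bbC^d$ via $R$ and $S\otimes\bbC^{d^m}$. Hence $\O_{E\oplus E}$ and $\O_{F\oplus F}$ are gauge-equivariantly Morita equivalent for \emph{every} shift equivalent pair $E,F$.
\end{remark}

%%%%%%%%%%%%%%%%
\section{Graphs and the Classification of Gauge Actions}\label{S:graphs}
%%%%%%%%%%%%%%%%

For a graph $G$ and $z\in\bbT^{G^1}$, let $\chi_z$ be the automorphism of $\ca(G)$ that fixes each $p_v$ and sends $s_e$ to $z_es_e$.

\subsection{Finite graphs}
Let $G$ be finite, with sinks allowed, and write $D=D(G)$. For $u\in U(D)$ let $\lambda_u$ be the morphism that fixes each $p_v$ and sends $s_e$ to $us_e$. Again $\Ad x=\lambda_{x\ts(x)^*}$ for $x\in U(D)$. Every morphism $\theta$ that fixes the $p_v$ is of the form $\lambda_u$, with
\begin{equation}\label{eq:u}
u=\sum_e\theta(s_e)s_e^*+\sum_{v\text{ a sink}}p_v.
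\end{equation}

Fix a minimal non-empty hereditary set of vertices. We write $H$ both for this set and for the subgraph that it spans. It is a sink, a cycle without exits, or a graph as in Section \ref{S:towers}. Put $Q_0=\sum_{v\in H}p_v$. For $j\geq1$ let $Q_j$ be the sum of the $s_\mu s_\mu^*$ over the paths $\mu$ of length $j$ whose only vertex in $H$ is the last one. These are orthogonal projections in $D$, and $\sigma(Q_j)=Q_{j+1}$ for $j\geq1$. The ideal $I$ generated by $Q_0$ is the closed span of the $s_\mu s_\nu^*$ with $r(\mu)=r(\nu)\in H$. The projections $q_k=Q_0+\dots+Q_k$ form an approximate unit for $I$.

\begin{lemma}\label{L:terminal}
A unitary $u\in D$ is an approximate coboundary in each of the following cases:
\begin{enumerate}
\item $H$ is neither a sink nor a cycle, and $u\in1+D\cap I$;
\item $H$ is a sink or a cycle, and $u\in1+PDP$, where $P=Q_1+\dots+Q_k$.
\end{enumerate}
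\end{lemma}
\begin{proof}
(1) Let $I_k$ be the span of the $s_\mu s_\nu^*\in D$ with $|\mu|=|\nu|=k$ and $r(\mu)\in H$. These are increasing finite dimensional algebras, with units $\sigma^k(Q_0)=q_k$ and with union dense in $D\cap I$. So we may assume that $u\in1+I_k$. Identify $D(H)$ with $Q_0D$, on which the shift of $H$ is $d\mapsto Q_0\sigma(d)$. Lemma \ref{L:tower} applies with $\kappa_k=\sigma^k|_{D(H)}$ and $C=\pi$.

(2) The spectral subspaces of $Q_0\ca(G)Q_0=\ca(H)$ are finite dimensional, and $P$ is a finite sum of projections $s_\mu s_\mu^*$ with $r(\mu)\in H$. Hence $PDP$ is finite dimensional. Write $u=e^{ih}$ with $h=h^*\in PDP$. For real $t$ put
\[
u_t=e^{ith},\qquad\sigma_t=\Ad u_t\circ\sigma,\qquad\Psi_t(d)=P\sigma_t(d)P\quad(d\in PDP).
\]
The positive map $\Psi_0$ is nilpotent, since $\Psi_0^k(P)=0$. So the real analytic function $t\mapsto\det(\id-\Psi_t)$ equals $1$ at $t=0$, and has only finitely many zeros in $[0,1]$. We will show that the Lipschitz function $t\mapsto\delta(u_t)$ has derivative zero at every other point. This gives $\delta(u)=\delta(1)=0$.

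Fix $t$ with $\id-\Psi_t$ invertible. The sequence $\Psi_t^j(P)$ decreases to a fixed point of $\Psi_t$, hence to $0$. Let $Q=1-Q_0$. Since $H$ is hereditary we have $\sigma(Q)\leq Q$, so $\sigma_t$ preserves $QDQ$. Moreover $P\sigma(Q)=Q_2+\dots+Q_k=P\sigma(P)$, and $u_t$ commutes with $P$. It follows that $P\sigma_t(d)P=\Psi_t(PdP)$ for $d\in QDQ$. By induction, the projections $P_j=\sigma_t^j(P)$ satisfy $PP_jP=\Psi_t^j(P)$. Thus
\[
\nor{P_iP_{i+j}}\leq\nor{PP_j}=\Vert\Psi_t^j(P)\Vert^{1/2}\longrightarrow0\qquad(j\to\infty),
\]
uniformly in $i$. Consequently $\Vert N^{-1}\sum_{j<N}P_j\Vert^2\leq N^{-2}\sum_{i,j<N}\nor{P_iP_j}\to0$. As $-\nor{h}P\leq h\leq\nor{h}P$, the averages $h_N=N^{-1}\sum_{j<N}\sigma_t^j(h)$ tend to $0$ in norm.

For fixed $N$, the self-adjoint element $y=N^{-1}\sum_{i<N}\sum_{j<i}\sigma_t^j(h)$ satisfies $y-\sigma_t(y)=h-h_N$. Hence, as $\ep\to0$,
\[
e^{i\ep y}u_t\,\ts(e^{i\ep y})^*=e^{i\ep y}e^{-i\ep\sigma_t(y)}u_t=u_{t+\ep}-i\ep h_Nu_t+O(\ep^2).
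\]
By \eqref{eq:delta} we get $\limsup_{\ep\to0}|\delta(u_{t+\ep})-\delta(u_t)|/|\ep|\leq\nor{h_N}$. Letting $N\to\infty$ completes the proof.
\end{proof}

\begin{remark}\label{R:sinks}
Suppose that $z_e=1$ unless $r(e)$ is a sink. Then $\chi_z$ is a pointwise limit of automorphisms $\Ad x$ with $x\in U(D)$. Indeed, we may treat one sink at a time, and then $\chi_z=\lambda_u$ with $u=1+\sum_e(z_e-1)s_es_e^*\in1+Q_1DQ_1$.
\end{remark}

\begin{theorem}\label{T:finite}
Let $G$ be a finite graph. Every morphism $\theta\colon\ca(G)\to\ca(G)$ that fixes the vertex projections is a pointwise limit of automorphisms $\Ad x\circ\chi_z$, with $x\in U(D(G))$ and $z\in\bbT^{G^1}$.
\end{theorem}
\begin{proof}
These automorphisms form a group $\Gamma$. Measure the distance between two morphisms that fix the $p_v$ by $\max_e\nor{\theta(s_e)-\theta'(s_e)}$. Composing $\theta$ on the left with an element of $\Gamma$ does not change its distance to $\Gamma$. We show that this distance is zero by induction on the number of vertices.

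Let $H$ and $I$ be as above. The quotient $\ca(G)/I$ is $\ca(G')$, where the possibly empty graph $G'$ is obtained by deleting the saturation of $H$ \cite[Theorem 4.9]{Rae05}. Since $\theta(Q_0)=Q_0$, the map $\theta$ descends to $\ca(G')$, where the inductive hypothesis applies. The map $D(G)\to D(G')$ is onto and $U(D(G'))$ is connected, so the approximating automorphisms lift to $\Gamma$. After composing $\theta$ with the inverse of such a lift, the unitary in \eqref{eq:u} is as close to $1$ modulo $I$ as we wish. It is then close to a unitary of $1+D\cap I$. So it suffices to prove that $\lambda_u\in\overline\Gamma$ for unitaries $u\in1+D\cap I$.

If $H$ is neither a sink nor a cycle, this follows from Lemma \ref{L:terminal}(1). Otherwise, by approximation, assume that $u\in1+q_kDq_k$. For $v\in H$ we have $p_vD=\bbC p_v$, so $up_v=c_vp_v$ with $c_v\in\bbT$. Put $d=1+\sum_{v\in H}(c_v-1)p_v$. Then $\lambda_d=\chi_z$, where $z_e=c_{s(e)}$ if $s(e)\in H$ and $z_e=1$ otherwise. Moreover $\chi_z^{-1}\lambda_u=\lambda_{u'}$, where $u'=\chi_z^{-1}(u)d^*\in1+PDP$. Lemma \ref{L:terminal}(2) applies to $u'$.
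\end{proof}

\subsection{Countable graphs}
In order to treat conjugacy and Morita equivalence together, let $\fG$ be the class of $\bbT$-algebras $\P=\ca(G)\otimes\K(\H)$. Here $G$ is a countable graph, and $\H$ has a finite or countable orthonormal basis of homogeneous vectors, of which the one indexed by $0$ has degree $0$. We write $e_{ij}$ for the corresponding matrix units and identify $\ca(G)$ with $\ca(G)\otimes e_{00}$.

The ordered group $K_0^\bbT(\P)$ is the $K_0$-group of $\widehat\P=(\P\otimes\K(\ell^2\bbZ))_0\simeq\P\rtimes\bbT$, where the matrix unit $f_{ij}$ of $\K(\ell^2\bbZ)$ has degree $i-j$. It is a $\bbZ[\sx,\sx^{-1}]$-module, with $\sx$ induced by $f_{ij}\mapsto f_{i+1,j+1}$. For a projection $p\in\P_0$ we write $[p]=[p\otimes f_{00}]$. These classes form the \emph{scale} $\Sigma(\P)$.

For $\P=\ca(G)$, the algebra $\widehat\P$ is generated by the elements $p_v\otimes f_{ii}$ and $s_e\otimes f_{i,i+1}$, which form a Cuntz-Krieger family for the acyclic skew product graph $G\times\bbZ$. So $\widehat\P$ is AF, and the classes $[p_v]$ generate $K_0^\bbT(\P)$ as a module \cite{DT02,DT05}. For general $\H$ this algebra is a full corner of $\widehat\P$, so the same statements hold and the ordered module is unchanged. From the elementary theory of AF algebras we obtain the following, for projections $p,q\in\P_0$.
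\begin{itemize}
\item[(K1)] $[p]=\sx^n[q]$ if and only if $p=yy^*$ and $q=y^*y$ for some $y\in\P_n$.
\item[(K2)] If $0\leq g\leq[p]$, then $g$ is the class of a subprojection of $p$ in $\P_0$.
\item[(K3)] Partial isometries of $\P_0$ extend to unitaries of its unitization.
\end{itemize}

The next lemma is the $\ca$-version of the lifting theorems of Arnone \cite{Arn23} and Va\v{s} \cite{Vas23}.

\begin{lemma}\label{L:exist}
Let $\P,\Q\in\fG$. Every positive module map $\kappa\colon K_0^\bbT(\P)\to K_0^\bbT(\Q)$ with $\kappa(\Sigma(\P))\subseteq\Sigma(\Q)$ is induced by a morphism.
\end{lemma}
\begin{proof}
We choose, one at a time, orthogonal projections $p'_{v,i}\in\Q_0$ of class $\kappa[p_v\otimes e_{ii}]$. Suppose that $p$ is the sum of those already chosen and that $g$ is the next class. Then $[p]+g=[q]$ for a projection $q\in\Q_0$. By (K1)--(K3) we may conjugate $q$ so that $q\geq p$, and we take $q-p$. By (K1) there are partial isometries $y_{v,i}$ from $p'_{v,0}$ to $p'_{v,i}$, of the same degree as $e_{i0}$, with $y_{v,0}=p'_{v,0}$.

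For each $v$, use (K2) and positivity of $\kappa$ to choose successively orthogonal invariant projections $q_e\leq p'_{v,0}$ of class $\kappa[s_es_e^*]=\sx[p'_{r(e),0}]$, for $s(e)=v$. If $v$ emits a finite non-zero number of edges, then $p'_{v,0}-\sum_eq_e$ has class zero, so it vanishes. By (K1) there are partial isometries $s'_e\in\Q_1$ from $p'_{r(e),0}$ to $q_e$. The family $(p'_{v,0},s'_e)$ defines a morphism $\varphi_0$ on $\ca(G)$. Extend it by $\varphi(a\otimes e_{ij})=y_{v,i}\varphi_0(a)y_{w,j}^*$ for $a\in p_v\ca(G)p_w$. The induced map agrees with $\kappa$ on the generators $[p_v]$.
\end{proof}

In the next proof, the reduction to an endomorphism $\lambda_u$ is analogous to the twisting by locally inner automorphisms of Ara and Pardo \cite{AP14}. Theorem \ref{T:finite} is what removes the twist.

\begin{proposition}\label{P:unique}
Let $\P=\ca(G)\otimes\K(\H)\in\fG$. If a morphism $\theta\colon\P\to\P$ induces the identity on $K_0^\bbT(\P)$, then $\theta\sim_a\chi_z\otimes\id$ for some $z\in\bbT^{G^1}$.
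\end{proposition}
\begin{proof}
Fix $\ep>0$, a finite subgraph $G_0$, and a finite set $L\ni0$ of basis indices. We will find $z$ and an invariant unitary $X$ such that $\theta$ and $\Ad X\circ(\chi_z\otimes\id)$ agree within $\ep$ on the elements $s_e$ and $p_v\otimes e_{ij}$, for $e\in G_0^1$, $v\in G_0^0$ and $i,j\in L$. This suffices: along an exhausting sequence of such data we may pass to a subsequence for which the $z$ converge in the compact space $\bbT^{G^1}$.

By (K1) there are partial isometries $w_v\in\P_0$ from $p_v$ to $\theta(p_v)$. The invariant partial isometry $\sum_{v\in G_0^0,\,i\in L}\theta(p_v\otimes e_{i0})w_v(p_v\otimes e_{0i})$ extends to a unitary by (K3). After conjugating, we may therefore assume that $\theta$ fixes the elements $p_v\otimes e_{ij}$ in question. Then $\sum_{e\in G_0^1}\theta(s_e)s_e^*$ is a partial isometry in the unital AF algebra $\bigoplus_{v\in G_0^0}p_v\ca(G)_0p_v$. Extend it to a unitary of this algebra, and approximate. We obtain a finite subgraph $G_1\supseteq G_0$, whose $p_v$ and $s_e$ generate a subalgebra $C$, and a unitary $u\in\bigoplus_{v\in G_1^0}p_vC_0p_v$ with
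\[
\nor{\theta(s_e)-us_e}<\ep/2\qquad(e\in G_0^1).
\]

The algebra $C$ is itself a finite graph algebra \cite{MT04}, as follows. If $v$ emits an edge of $G_1$, put $g_v=p_v-\sum_{e\in G_1^1,\,s(e)=v}s_es_e^*$, and otherwise put $g_v=0$. Form $G_2$ by adding to $G_1$ a sink $v'$ whenever $g_v\neq0$, and an edge $e'$ from $s(e)$ to $r(e)'$ whenever $g_{r(e)}\neq0$. Assign to $v,v',e,e'$ the elements
\[
p_v-g_v,\qquad g_v,\qquad s_e(p_{r(e)}-g_{r(e)}),\qquad s_eg_{r(e)}.
\]
By the gauge-invariant uniqueness theorem this identifies $\ca(G_2)$ equivariantly with $C$. The projection of a sink is central in the fixed point algebra, so $u\in D(G_2)$. The endomorphism $\lambda_u$ of $\ca(G_2)$ sends each of the original generators $s_e$, $e\in G_1^1$, to $us_e$.

By Theorem \ref{T:finite}, $\lambda_u$ is approximated by automorphisms $\Ad x\circ\chi_z$ of $\ca(G_2)$. By Remark \ref{R:sinks} we may arrange that $z_{e'}=z_e$ for all added edges. So there are $x\in U(D(G_2))$ and $z\in\bbT^{G_1^1}$ with $\nor{us_e-z_exs_ex^*}<\ep/2$ for the original generators $s_e$. Extend $z$ to $G^1$ and put $X=1+\sum_{i\in L}(x-1_C)\otimes e_{ii}$. This invariant unitary commutes with the elements $p_v\otimes e_{ij}$ in question, so it has the required property.
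\end{proof}

We can now prove the classification theorem.

\begin{theorem}\label{T:class}
Let $\P,\Q\in\fG$. Every isomorphism $\kappa\colon K_0^\bbT(\P)\to K_0^\bbT(\Q)$ of ordered $\bbZ[\sx,\sx^{-1}]$-modules with $\kappa(\Sigma(\P))=\Sigma(\Q)$ is induced by an equivariant $*$-isomorphism. In particular, for arbitrary countable graphs $G$ and $G'$, the algebras $\ca(G)$ and $\ca(G')$ are
\begin{enumerate}
\item gauge-equivariantly isomorphic if and only if their $K_0^\bbT$-groups are isomorphic as scaled ordered modules;
\item gauge-equivariantly Morita equivalent if and only if their $K_0^\bbT$-groups are isomorphic as ordered modules.
\end{enumerate}
\end{theorem}
\begin{proof}
By Lemma \ref{L:exist}, $\kappa$ and $\kappa^{-1}$ are induced by morphisms $\varphi$ and $\psi$. By Proposition \ref{P:unique}, $\psi\varphi$ and $\varphi\psi$ are approximately invertible. Lemma \ref{L:Elliott} gives an isomorphism $\varphi'\sim_a\varphi$, which also induces $\kappa$.

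For (1) take $\H=\bbC$. For (2) take $\H=\H_\bbT$. Then $\P_0$ is a stable full corner of $\widehat\P$, so the scale is the whole positive cone. The converse implications hold because the ordered module $K_0^\bbT$ is invariant under equivariant Morita equivalence, and the scale is invariant under equivariant isomorphism.
\end{proof}

\begin{remark}
If $G^0$ is finite, then (K2) shows that the scale is the interval from $0$ to $[1]$. So Theorem \ref{T:class}(1) contains the $\ca$-version of the pointed conjecture of \cite{Haz13}.
\end{remark}

%%%%%%%%%%%%%%%%
\section{Applications to Pimsner Dilations}\label{S:app}
%%%%%%%%%%%%%%%%

Recall from \cite[Section 3]{KK14} that the Pimsner dilation $E_\infty$ is the spectral subspace $(\O_E)_1$, viewed as a correspondence over $(\O_E)_0$. Recall also that the non-degenerate, regular correspondences over $c_0(V)$, for $V$ countable, are those of the countable row-finite graphs without sinks, and that their Cuntz-Pimsner algebras are the graph algebras \cite{CDE24,Rae05}. Below, products of subspaces denote closed linear spans. The following lemma is standard.

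\begin{lemma}\label{L:sat}
Let $\P,\Q$ be $\bbT$-algebras with $\P_1\P_1^*=\P_1^*\P_1=\P_0$, and likewise for $\Q$. If they are equivariantly Morita equivalent, then $\P_1\sme\Q_1$.
\end{lemma}
\begin{proof}
The hypothesis gives $\P_n\P_{-n}=\P_0$ for all $n\in\bbZ$. Let $M$ be an equivariant imprimitivity bimodule, with spectral subspaces $M_n$. Then $M_n=\P_n\P_{-n}M_n\subseteq\P_nM_0$. So $M_n=\P_nM_0$, and similarly $M_n=M_0\Q_n$. It follows that $M_0$ is full on both sides, so it is a $\P_0$-$\Q_0$-imprimitivity bimodule. Multiplication gives $\P_1\otimes M_0\approx M_1\approx M_0\otimes\Q_1$.
\end{proof}

\begin{theorem}\label{T:dilations}
Let ${}_AE_A$ and ${}_BF_B$ be full, non-degenerate and regular $\ca$-correspondences over separable $\ca$-algebras, with $E\se F$. Then
\[
E_\infty\otimes\O_\infty\sme F_\infty\otimes\O_\infty\quad\text{and}\quad(E\oplus E)_\infty\sme(F\oplus F)_\infty.
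\]
Moreover $E_\infty\sme F_\infty$ if $E$ and $F$ are proper multiples, or if $A=c_0(V)$ and $B=c_0(W)$ for countable sets $V$ and $W$.
\end{theorem}
\begin{proof}
Regularity and fullness give $A\subseteq t(E)t(E)^*$ and $A=t(E)^*t(E)$. So Lemma \ref{L:sat} applies to all the $\bbT$-algebras involved. Every assertion but the last now follows from Theorems \ref{T:Oinfty} and \ref{T:multiples} and Remark \ref{R:double}. In the last case $\O_E$ and $\O_F$ are graph algebras. The maps $\lambda_u$ and $\lambda_{u'}$ of Proposition \ref{P:reduction} fix the vertex projections, so they act trivially on $K_0^\bbT$. Thus $\varphi$ and $\psi$ induce mutually inverse maps of ordered modules, and Theorem \ref{T:class}(2) applies.
\end{proof}

We close with the answer to Question 2. Here $\bbK$ denotes the compact operators on $\ell^2(\bbN)$ with the trivial action, and $X_G$ is the correspondence of $G$.

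\begin{corollary}\label{C:Hazrat}
Let $G$ and $G'$ be finite graphs without sinks or sources. The following are equivalent:
\begin{enumerate}
\item the adjacency matrices of $G$ and $G'$ are shift equivalent;
\item $(X_G)_\infty\sme(X_{G'})_\infty$;
\item $(\ca(G)\otimes\bbK,\gamma\otimes\id)$ and $(\ca(G')\otimes\bbK,\gamma\otimes\id)$ are isomorphic.
\end{enumerate}
\end{corollary}
\begin{proof}
Condition (1) gives $X_G\se X_{G'}$, so it implies (2) by Theorem \ref{T:dilations}. The equivalence of (2) and (3) is \cite[Theorem 3.17]{CDE24}. Finally, $K_0^\bbT(\ca(G))$ is Krieger's dimension module, which determines the matrix up to shift equivalence \cite{Kri80}; see also \cite{CDE24}. Hence (3) implies (1).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHL22} P. Ara, R. Hazrat and H. Li, \emph{Graded $K$-theory, filtered $K$-theory and the classification of graph algebras}, Ann. K-Theory \textbf{7} (2022).

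\bibitem{AP14} P. Ara and E. Pardo, \emph{Towards a $K$-theoretic characterization of graded isomorphisms between Leavitt path algebras}, J. K-Theory \textbf{14} (2014).

\bibitem{Arn23} G. Arnone, \emph{Lifting morphisms between graded Grothendieck groups of Leavitt path algebras}, J. Algebra \textbf{631} (2023).

\bibitem{BD26} B. Bilich and A. Dor-On, \emph{Graded classification of Leavitt path algebras in terms of strong shift equivalence}, arXiv:2609.11834.

\bibitem{BDR24a} B. Bilich, A. Dor-On and E. Ruiz, \emph{Equivariant homotopy classification of graph C*-algebras}, arXiv:2408.09740.

\bibitem{BDR24b} B. Bilich, A. Dor-On and E. Ruiz, \emph{Shift equivalence relations through the lens of C*-correspondences}, arXiv:2411.05598.

\bibitem{Bou68} N. Bourbaki, \emph{Groupes et alg\`ebres de Lie, Chapitres 4, 5 et 6}, Hermann, 1968.

\bibitem{BK00} O. Bratteli and A. Kishimoto, \emph{Trace scaling automorphisms of certain stable AF algebras II}, Q. J. Math. \textbf{51} (2000).

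\bibitem{CDE24} T. M. Carlsen, A. Dor-On and S. Eilers, \emph{Shift equivalences through the lens of Cuntz-Krieger algebras}, Anal. PDE \textbf{17} (2024), 345--377.

\bibitem{CHS12} R. Conti, J. H. Hong and W. Szyma\'nski, \emph{Endomorphisms of graph algebras}, J. Funct. Anal. \textbf{263} (2012).

\bibitem{Cun81} J. Cuntz, \emph{$K$-theory for certain C*-algebras}, Ann. of Math. \textbf{113} (1981).

\bibitem{DT02} D. Drinen and M. Tomforde, \emph{Computing $K$-theory and Ext for graph C*-algebras}, Illinois J. Math. \textbf{46} (2002).

\bibitem{DT05} D. Drinen and M. Tomforde, \emph{The C*-algebras of arbitrary graphs}, Rocky Mountain J. Math. \textbf{35} (2005).

\bibitem{ERS22} S. Eilers, E. Ruiz and A. Sims, \emph{Amplified graph C*-algebras II: reconstruction}, Proc. Amer. Math. Soc. Ser. B \textbf{9} (2022).

\bibitem{Ery22} M. Ery\"uzl\"u, \emph{Passing C*-correspondence relations to the Cuntz-Pimsner algebras}, arXiv:2107.10486.

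\bibitem{EK97} D. E. Evans and A. Kishimoto, \emph{Trace scaling automorphisms of certain stable AF algebras}, Hokkaido Math. J. \textbf{26} (1997).

\bibitem{Haz13} R. Hazrat, \emph{The graded Grothendieck group and the classification of Leavitt path algebras}, Math. Ann. \textbf{355} (2013).

\bibitem{HO84} R. H. Herman and A. Ocneanu, \emph{Stability for integer actions on UHF C*-algebras}, J. Funct. Anal. \textbf{59} (1984).

\bibitem{KK14} E. T. A. Kakariadis and E. G. Katsoulis, \emph{C*-algebras and equivalences for C*-correspondences}, J. Funct. Anal. \textbf{266} (2014); corrigendum (2022); arXiv:1210.6066.

\bibitem{Kis96} A. Kishimoto, \emph{The Rohlin property for shifts on UHF algebras and automorphisms of Cuntz algebras}, J. Funct. Anal. \textbf{140} (1996).

\bibitem{Kri80} W. Krieger, \emph{On dimension functions and topological Markov chains}, Invent. Math. \textbf{56} (1980).

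\bibitem{LE26} B. Li and M. Ery\"uzl\"u Paulovicks, \emph{Equivalences of C*-correspondence relations}, arXiv:2611.26288.

\bibitem{MS19} R. Meyer and C. F. Sehnem, \emph{A bicategorical interpretation for relative Cuntz-Pimsner algebras}, Math. Scand. \textbf{125} (2019).

\bibitem{MP84} J. A. Mingo and W. J. Phillips, \emph{Equivariant triviality theorems for Hilbert C*-modules}, Proc. Amer. Math. Soc. \textbf{91} (1984).

\bibitem{MPT08} P. S. Muhly, D. Pask and M. Tomforde, \emph{Strong shift equivalence of C*-correspondences}, Israel J. Math. \textbf{167} (2008).

\bibitem{MT04} P. S. Muhly and M. Tomforde, \emph{Adding tails to C*-correspondences}, Doc. Math. \textbf{9} (2004).

\bibitem{Phi00} N. C. Phillips, \emph{A classification theorem for nuclear purely infinite simple C*-algebras}, Doc. Math. \textbf{5} (2000).

\bibitem{Rae05} I. Raeburn, \emph{Graph algebras}, CBMS Regional Conference Series in Mathematics \textbf{103}, Amer. Math. Soc., 2005.

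\bibitem{Ror95} M. R{\o}rdam, \emph{Classification of Cuntz-Krieger algebras}, K-Theory \textbf{9} (1995).

\bibitem{Ror02} M. R{\o}rdam, \emph{Classification of nuclear, simple C*-algebras}, Encyclopaedia Math. Sci. \textbf{126}, Springer, 2002.

\bibitem{Vas23} L. Va\v{s}, \emph{The functor $K_0^{\mathrm{gr}}$ is full and only weakly faithful}, Algebr. Represent. Theory \textbf{26} (2023).

\bibitem{Vas25} L. Va\v{s}, \emph{The Graded Classification Conjecture holds for graphs with disjoint cycles}, arXiv:2505.16706.

\bibitem{Wil73} R. F. Williams, \emph{Classification of subshifts of finite type}, Ann. of Math. \textbf{98} (1973); errata, \textbf{99} (1974).

\end{thebibliography}

\end{document}
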